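\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumerate,hyperref}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}\newcommand{\bB}{\mathbf B}
\newcommand{\bT}{\mathbf T}\newcommand{\bU}{\mathbf U}\newcommand{\bW}{\mathbf W}
\newcommand{\bX}{\mathbf X}\newcommand{\bY}{\mathbf Y}\newcommand{\bZ}{\mathbf Z}
\newcommand{\bS}{\mathbf S}\newcommand{\bO}{\mathbf O}\newcommand{\bN}{\mathbf N}
\newcommand{\bP}{\mathbf P}\newcommand{\bQ}{\mathbf Q}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
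\newcommand{\cM}{\mathcal M}\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}\newcommand{\cX}{\mathcal X}
\newcommand{\F}{\mathbb F}\newcommand{\R}{\mathbb R}\newcommand{\A}{\mathbb A}
\newcommand{\gen}{\mathsf g}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\step}[2]{\par\smallskip\noindent\textit{Step #1. #2}\par\noindent}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\pol}{pol}\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\lct}{lct}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{Convergence of orbital integrals on reductive groups in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Reductive group, local field of positive characteristic, orbital integral, Deligne -- Ranga Rao theorem, log canonical threshold}
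\subjclass{22E35, 20G25, 11S80}

\begin{abstract}
We prove that every conjugacy class of a reductive group over a local field of positive characteristic supports an invariant Radon measure, and likewise every adjoint and coadjoint orbit. This extends the theorem of Deligne and Ranga Rao to all groups and all characteristics. Along the way we show, without resolution of singularities, that the log canonical threshold is a lower bound for the exponent of integrability over such a field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We prove that all orbital integrals on a reductive group over a local field of positive characteristic converge. We impose no condition on the group, on the characteristic or on the conjugacy class. In characteristic zero this is a theorem of Deligne and Ranga Rao, see \cite{RR72}.

From now on $F=\F_\ell((t))$ is a local field of characteristic $p$, with normalized valuation $\val$. We fix a connected reductive $F$-group $\bG$ and put $G:=\bG(F)$.

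\subsection{The Deligne -- Ranga Rao theorem}
\begin{theorem}[\cite{RR72}]
Let $H$ be the group of points of a connected reductive group over a local field of characteristic zero, and let $x\in H$. Then the centralizer $H_x$ is unimodular, and $\int_{H_x\backslash H}f(h^{-1}xh)\,dh$ converges absolutely for every $f\in C_c(H)$.
\end{theorem}
The proof reduces to a unipotent $x$ by the Jordan decomposition, passes to the Lie algebra, and describes the orbit by means of an $\mathfrak{sl}_2$-triple. Over $F$ each of these steps can fail. Moreover, the centralizer need not be smooth, and one geometric class can contain a continuum of rational classes. This happens already for $\mathrm{SL}_2$ when $p=2$.

\subsection{Notation}
\begin{itemize}
\item Call a finite-dimensional algebraic representation $\bW$ of $\bG$ \emph{small} if, for every cocharacter $\mu$ of a maximal torus of $\bG_{\bar F}$,
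$$\sum_{\chi}\max(0,\pr\chi\mu)\leq\sum_\alpha\max(0,\pr\alpha\mu).$$
Here $\chi$ runs over the weights of $\bW$, with multiplicities, and $\alpha$ over the roots. Both $\Lie(\bG)$ and $\Lie(\bG)^*$ are small.
\item For a non-zero tuple $f=(f_1,\dots,f_r)$ of polynomials over $F$ in $d$ variables put
$$\lct(f):=\inf_{N\geq1}\frac1N\operatorname{codim}\{y\in(\bar F[s]/s^N)^d\mid f(y)=0\}.$$
This is the log canonical threshold of the ideal $(f)$, see \cite{Mus02,Zhu17}.
\end{itemize}

\subsection{Main results}
\begin{introtheorem}[\S\ref{sec:proof}]\label{thm:A}
Let $x\in G$. Then the centralizer $G_x$ is unimodular, and for every $f\in C_c(G)$ the integral
$$\int_{G_x\backslash G}f(g^{-1}xg)\,dg$$
converges absolutely.
\end{introtheorem}

\begin{introtheorem}[\S\ref{sec:proof}]\label{thm:B}
Let $\bW$ be a small representation, for example $\Lie(\bG)$ or $\Lie(\bG)^*$, and let $x\in\bW(F)$. Then the stabilizer $G_x$ is unimodular, and $\int_{G_x\backslash G}f(g^{-1}x)\,dg$ converges absolutely for every $f\in C_c(\bW(F))$.
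\end{introtheorem}

One ingredient of the proof is a substitute for resolution of singularities. It also gives the following result, which does not involve groups.

\begin{introtheorem}[\S\ref{ssec:lct}]\label{thm:C}
For $0<c<\lct(f)$ the function $(\max_i|f_i|)^{-c}$ is locally integrable on $F^d$.
\end{introtheorem}

\subsection{Motivation}
Aizenbud, Gourevitch, Kazhdan and Sayag \cite{AGKSa} express the character of a tempered representation through truncated averages of a matrix coefficient under conjugation. Their formula belongs to a program of carrying Harish-Chandra's harmonic analysis over to every positive characteristic, in which estimates of such averages by orbital integrals play a central role, see \cite{AGKSb,AGKSc,AAGKS}.

That harmonic analysis rests on two families of invariant distributions, the characters and the orbital integrals. In small characteristic the second family was not known to exist, and this gets in the way of even formulating germ expansions and local character expansions. For instance, it is one of the reasons for the restriction on $p$ in \cite{Tsa26}. As noted in \cite{KP26}, such a restriction is especially serious over a global function field, since it excludes all places at once.

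\subsection{Related results}
For semisimple $x$ the argument from characteristic zero carries over. Beyond this, the cases of Theorem \ref{thm:A} known to us are the following.
\begin{enumerate}
\item Inner forms of $\mathrm{GL}_n$, in every characteristic \cite{How74,DKV84}.
\item Unipotent elements, when $p$ avoids a list of primes that includes the bad ones; and all elements, when in addition $p-1$ exceeds the semisimple rank \cite[Theorems 58 and 61]{McN04}. That paper also treats the Lie algebra.
\item Unitary groups, in every characteristic \cite{KP26}. Kim and Park expect their method to extend to the other classical groups for $p\neq2$.
\end{enumerate}
In every characteristic, Lemaire \cite{Lem22} constructs an invariant Radon measure on each unipotent $F$-stratum. A stratum may consist of infinitely many classes.

Theorem \ref{thm:C} is standard when log resolutions are available, and resolution is assumed for a similar purpose in \cite{AGKSd}. Unconditional lower bounds for the exponent of integrability, in terms of degrees, were obtained in \cite{GH}.

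\subsection{Idea of the proof of Theorem \ref{thm:A}}
Weil \cite{Wei65} and Igusa \cite{Igu71} used reduction theory to prove that integrals of theta series converge, for representations whose weights are strictly dominated by the roots. This controls all the orbits of global points at once, with no classification. Our argument is inspired by theirs. There are two obstacles: conjugation is the borderline case of their criterion, and a local class need not contain a global point. We proceed in three steps.

\begin{itemize}
\item If the orbit has too much mass near its boundary, then a polydisc of almost the same volume lies near the boundary. To find it we choose coordinates that are almost optimal for a limiting valuation, as in the theory of K\"ahler seminorms \cite{Tem16}. The first order derivations are then almost bounded. Iterating the Frobenius, in the spirit of Dwork, bounds all the higher derivatives as well.
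\item A polydisc is described by finitely many inequalities. Hence we can specialize $x$ to a function field in such a way that a similar polydisc exists over \emph{almost every} place, after an extension of comparatively small ramification.
\item We consider $\bG$-bundles on a curve, with a section of the associated bundle of orbits that passes through these polydiscs at many places. Deformation theory bounds the dimension of the space of such pairs from below, and reduction theory bounds it from above. The two bounds are incompatible.
\end{itemize}

Inseparability is handled throughout by Taylor expansion in $t$. Our use of the largest smooth subgroup of a stabilizer follows \cite{CGP15,GGM14}.

\subsection{Structure of the paper}
In \S\ref{sec:prelim} we set up Taylor expansions and limits of valued fields. In \S\ref{sec:disc} we construct the polydiscs and prove Theorem \ref{thm:C}. In \S\ref{sec:orbit} we attach a smooth homogeneous space to an orbit. In \S\ref{sec:global} we prove the global inequality (Theorem \ref{thm:global}) and deduce unimodularity. In \S\ref{sec:proof} we specialize the polydiscs and prove Theorems \ref{thm:A} and \ref{thm:B}. Appendix \ref{sec:GS} contains a statement on torsors that is used in \S\ref{sec:proof}.

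\section{Preliminaries}\label{sec:prelim}
\subsection{Conventions}
\begin{enumerate}
\item We put $k:=\bar\F_p$. The letter $L$ denotes a finite separable extension of $F$.
\item Groups act on the right. On a representation, $w\cdot g:=g^{-1}w$.
\item Let $v$ be a real valuation. For a tuple, a polynomial or a power series $P$, let $v(P)$ be the infimum of the valuations of its entries or coefficients. Put $\pol(P):=\max(0,-v(P))$. We write $P\approx Q$ if $v(P-Q)>v(Q)$.
\item A quasi-projective scheme $\bX$ comes with a fixed presentation $\bX=\bar\bX\smallsetminus\{\beta_1=\dots=\beta_j=0\}$, with $\bar\bX$ projective and the $\beta_i$ homogeneous. The \emph{height} of a point $\xi$ over a real valued field is $\hgt(\xi):=\max(0,\min_iv(\beta_i(\xi)))$. Here the homogeneous coordinates are normalized to have minimal valuation $0$.
\item For a group scheme $\bS$ of finite type over a field, $\bS^\natural$ is its largest smooth subgroup. It has the same points as $\bS$ over every separable extension, and its formation commutes with such extensions \cite[Lemma C.4.1]{CGP15}.
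\item The dimension of the empty set is $-\infty$.
\end{enumerate}

\subsection{Taylor expansion in $t$}
A \emph{$t$-field} is a field $\Omega\supset\F_p(t)$ such that $\Omega=\bigoplus_{j<p}t^j\Omega^p$. Examples are $F$ and $k(t)$, their separable algebraic extensions, and the completions of finite separable extensions of $k(t)$. An extension of a $t$-field is separable if and only if $t$ is not a $p$-th power in it.

A $t$-field has a unique ring homomorphism
$$\nabla:\Omega\to\Omega[[h]],\qquad\nabla a=\sum_i(\partial^{(i)}a)h^i,$$
with $\partial^{(0)}a=a$ and $\nabla t=t+h$. Explicitly, if $m$ is a power of $p$, then
\begin{equation}\label{eq:nabla}
\nabla\Bigl(\sum_{j<m}t^ja_j^m\Bigr)\equiv\sum_{j<m}(t+h)^ja_j^m\pmod{h^m}.
\end{equation}

\begin{definition}
Let $m$ be a power of $p$. An \emph{$m$-ring} is a ring $R\subset L$ generated by $t$ and by the $m$-th powers of the elements of a finitely generated ring $R_0$, where $t\in R_0\subset L$. By \eqref{eq:nabla} it is stable under $\partial^{(i)}$ for $i<m$.

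A \emph{specialization} of $R$ is a homomorphism $\sigma:R\to K_0$ to a finite separable extension of $k(t)$, which fixes $t$ and commutes with $\partial^{(i)}$ for $i<m$.
\end{definition}

Every finite subset of $L$ lies in an $m$-ring, and inverting a non-zero element of an $m$-ring gives an $m$-ring. Every $m$-ring has a specialization. Indeed, the fraction field of $R_0$ is separable over $\F_p(t)$, so there is an $\F_p[t]$-homomorphism $R_0\to\F_p(t)^{sep}$. By \eqref{eq:nabla} its restriction to $R$ is a specialization.

\subsection{Limits of valued fields}\label{ssec:limits}
Let $(\Omega_n,v_n)$ be real valued fields and let $T_n>0$ be numbers, which we call the \emph{scale}. Fix a non-principal ultrafilter. The ultraproduct of the $\Omega_n$ carries the function
$$v((a_n)):=\lim v_n(a_n)/T_n\in[-\infty,\infty].$$
The set $V:=\{v>-\infty\}$ is a valuation ring with maximal ideal $\{v=\infty\}$, and $v$ induces a real valuation on its residue field. Let $\bX$ be quasi-projective over a ring that maps to each $\Omega_n$ and whose image in the ultraproduct lies in $V$. For $\xi_n\in\bX(\Omega_n)$ the definitions give
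\begin{equation}\label{eq:bounded}
(\xi_n)\in\bX(V)\iff\lim\hgt(\xi_n)/T_n<\infty.
\end{equation}

\begin{notation}\label{not:VL}
When all the $\Omega_n$ are equal to $L$, with the valuation extending $\val$, and $T_n\to\infty$, we denote $V$ by $V_L$.
\end{notation}

The ring $V_L$ contains $L$, on which $v$ is trivial, and its fraction field is a $t$-field. It is henselian, being a localization of the ultrapower of the ring of integers of $L$. For $i<m$ the operator $\partial^{(i)}$ is $L^m$-linear, hence bounded on $L$. Therefore
\begin{equation}\label{eq:der.bounded}
v(\partial^{(i)}a)\geq v(a)\qquad(a\in V_L).
\end{equation}
Since $\partial^{(1)}(t-a^p)=1$, it follows that the residue field of $V_L$ is separable over $L$.

\begin{lemma}\label{lem:arc}
Let $a$ be a finite tuple in $V_L$, and let $P_i$ be finitely many polynomials over $L$. Let $I_i\subset\R\cup\{\infty\}$ be intervals with rational or infinite endpoints, such that $v(P_i(a))\in I_i$. Then for arbitrarily large integers $N$ there is a tuple $a'$ in $\bar L((s))$ with $\ord P_i(a')/N\in I_i$ for all $i$.
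\end{lemma}
\begin{proof}
Consider the following sentence with parameters in $L$: there are $a$ and $\varpi\neq0$ with $v(\varpi)>0$ and $v(P_i(a))\in I_i\cdot v(\varpi)$ for all $i$. It holds in an algebraic closure of the residue field of $V_L$. By quantifier elimination for algebraically closed non-trivially valued fields \cite{Rob56}, it holds in every such field that extends the trivially valued field $L$. So it has a solution in a finite extension of $\bar L((s))$, which is again a field of Laurent series over $\bar L$. Take $N=\ord\varpi$. Substituting a power of $s$ for $s$ makes $N$ large.
\end{proof}

\section{Polydiscs attached to sets of large volume}\label{sec:disc}
In this section $\bX$ is any smooth, geometrically irreducible, quasi-projective $F$-variety of dimension $d\geq1$, and $\omega$ is a nowhere vanishing $d$-form on it. Let $F_0\subset F$ be a countable $t$-field over which they are defined, and put $E:=F_0(\bX)$. For a separating transcendence basis $z=(z_1,\dots,z_d)$ of $E/F_0$ write $dz:=dz_1\wedge\dots\wedge dz_d$ and $d\log z:=dz/(z_1\cdots z_d)$.

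\subsection{Construction of the polydiscs}
\begin{prop}\label{prop:disc}
Let $\kappa>0$ and $T_n\to\infty$. Let $X_n\subset\bX(F)$ be measurable sets on which $\hgt=T_n$, with $|\omega|(X_n)\geq\ell^{-\kappa T_n}$. Then there are $\xi_n\in X_n$ with the following properties.
\begin{enumerate}
\item Evaluation at $\xi=(\xi_n)$ embeds $E$ in $V_F$.
\item For every $\epsilon>0$ there are a separating transcendence basis $z$, elements $r_1,\dots,r_d\in V_F^\times$ and $\eta>0$ such that
$$v\bigl((\omega/dz)\,r_1\cdots r_d\bigr)\leq\kappa+\epsilon,$$
and such that the $F_0$-linear Taylor homomorphism
$$\tau:E\to V_F[[u_1,\dots,u_d]],\qquad z_i\mapsto z_i+r_iu_i,\qquad\tau f=\sum_J(\tau_Jf)u^J,$$
satisfies $v(\tau_Jf)\geq v(f)+\eta|J|$ for all $f\in E$ and all $J$.
\end{enumerate}
\end{prop}
\begin{proof}
Call a sequence of subsets of the $X_n$ \emph{negligible} if its measures are $o(\ell^{-\kappa T_n})$. Proper closed subvarieties have measure zero, and we include in the sets below the points where the function in question is undefined.

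\step1{For every $f\in E^\times$ there is $A$ such that $\{|\val f|>AT_n\}$ is negligible.}
Since we can replace $f$ by $1/f$, it is enough to treat $\{\val f>AT_n\}$. Cover $\bX$ by finitely many affine charts, each with an \'etale map $y$ to $\A^d$. A point over a local ring lies in one of the charts. Hence, by \eqref{eq:bounded}, every $F$-point of height at most $T$, where $T\geq1$, lies in a chart in which its coordinates have $\pol=O(T)$. The same bound then holds for $y$ and for $\omega/dy$.

On each chart $f$ satisfies an equation $\sum a_i(y)f^i=0$ with $a_i\in F[y]$ and $a_0\neq0$. So $\val f>AT$ implies $\val a_0(y)\geq(A-O(1))T$. By the usual estimate for sublevel sets of a polynomial, the set of $y\in F^d$ with $\pol y=O(T)$ that satisfy this has measure at most $\ell^{-(cA-O(1))T}$, where $c>0$. The fibers of $y$ have bounded cardinality, so a large $A$ works.

\step2{For every separating transcendence basis $z$ and every $\epsilon>0$, the sequence $\{\val(\omega/d\log z)\geq(\kappa+\epsilon)T_n\}$ is negligible.}
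By Step 1 we may restrict to the points where $z$ is \'etale and $|\val z_i|\leq AT_n$ for all $i$. This set has $|d\log z|$-measure $O(T_n^d)$, which gives the claim.

\step3{Choice of $\xi$ and of $z$.}
Steps 1 and 2, with rational $\epsilon$, give countably many negligible sequences. By a diagonal argument we can choose $\xi_n\in X_n$ that avoids each of them for all large $n$. Then (1) holds, and
$$\kappa_0:=\sup_z v(\omega/d\log z)\leq\kappa.$$
Put $\eta:=\epsilon/(d(dp+1))$ and choose $z$ with $v(\omega/d\log z)\geq\kappa_0-\eta$. Let $\theta_i:=z_i\,\partial/\partial z_i$. If $\theta_if\neq0$, then replacing $z_i$ by $f$ gives another separating transcendence basis, and multiplies $d\log z$ by $\theta_if/f$. Hence
\begin{equation}\label{eq:theta}
v(\theta_if)\geq v(f)-\eta\qquad(f\in E).
\end{equation}

\step4{Let $q$ be a power of $p$. Every $f\in E$ can be written as
$$f=\sum_{0\leq j,I_1,\dots,I_d<q}t^jz^If_{jI}^q,\qquad f_{jI}\in E,\qquad v(z^If_{jI}^q)\geq v(f)-d(q-1)\eta.$$}
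First let $q=p$. We have $E=\bigoplus_Iz^IF_0E^p$, and the projection to the $I$-th summand is $\prod_i\bigl(1-(\theta_i-I_i)^{p-1}\bigr)$. By \eqref{eq:theta} it lowers $v$ by at most $d(p-1)\eta$. Next, $F_0E^p=\sum_{j<p}t^jE^p$, and $v(\sum_{j<p}t^ja_j^p)=\min_jv(a_j^p)$, because $t$ is a uniformizer of $F$. This settles the case $q=p$.

To pass from $q$ to $pq$, apply this case to each $f_{jI}$. The total loss is $d(q-1)\eta+qd(p-1)\eta=d(pq-1)\eta$.

\step5{Completion of the proof.}
Choose $r\in V_F$ with $v(r)=(dp+1)\eta$ and put $r_i:=rz_i$. The first inequality in (2) follows from the choice of $\eta$. For $J\neq0$ choose $q$ with $|J|<q\leq p|J|$. Modulo $(u_1^q,\dots,u_d^q)$ the map $\tau$ fixes $t$ and $E^q$. Therefore
$$\tau_Jf=r^{|J|}\sum_{j,I}\binom IJt^jz^If_{jI}^q,$$
and by Step 4 this has valuation at least $v(f)+(dp+1)\eta|J|-dp\eta|J|$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}\label{ssec:lct}
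By translation it is enough to integrate over $\F_\ell[[t]]^d$. We show that if $\kappa>0$ is rational, and the set $\{y\in\F_\ell[[t]]^d\mid\val f(y)=T\}$ has measure at least $\ell^{-\kappa T}$ for infinitely many $T$, then $\lct(f)\leq\kappa$. This implies the theorem.

Let $\bX:=\A^d\smallsetminus\{f=0\}$. Present it inside $\mathbb P^d$ by taking for $\beta_i$ the homogenization of $f_i$ times the equation of the hyperplane at infinity. Apply Proposition \ref{prop:disc} to the above sets, with $\omega=dy$ and a rational $\epsilon$. Let $\psi$ be the truncation of $(\tau y_1,\dots,\tau y_d)$ in a large degree. Then
$$v(\psi)\geq0,\qquad v(f\circ\psi)\geq1,\qquad v\bigl(\det\psi'(0)\bigr)\leq\kappa+\epsilon.$$
Apply Lemma \ref{lem:arc} to the coefficients of $\psi$. We get $N$ and a polynomial map $\tilde\psi$ over $\bar F[[s]]$, with $f\circ\tilde\psi\equiv0\pmod{s^N}$ and $e:=\ord\det\tilde\psi'(0)\leq(\kappa+\epsilon)N$.

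View $\tilde\psi$ as an endomorphism of the $\bar F$-variety $(\bar F[s]/s^N)^d$. The kernel of its differential at $0$ has dimension at most $e$, so its image has codimension at most $e$. Since $f$ vanishes on the image, $\lct(f)\leq\kappa+\epsilon$.\qed

\section{The homogeneous space attached to an orbit}\label{sec:orbit}
When the stabilizer is not smooth, the Zariski topology does not see the boundary of a rational orbit. In this section we detect this boundary by polynomials in the derivatives $\partial^{(i)}$.

\subsection{Jets}
Let $m$ be a power of $p$. For an affine $L$-scheme $\bY$ of finite type define $J_m\bY$ by $J_m\bY(A):=\bY(A[h]/h^m)$, where $L$ maps to $A[h]/h^m$ through $\nabla$. We denote the projection $J_m\bY\to\bY$ by $j\mapsto\bar j$. For a $t$-field $\Omega\supset L$ we get a section $\nabla:\bY(\Omega)\to J_m\bY(\Omega)$, functorial in $\bY$.

\begin{lemma}\label{lem:jets}
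Let $\bH$ be a smooth affine $L$-group, let $x$ be an $L$-rational vector in a representation of $\bH$, and let $\bS$ be its scheme-theoretic stabilizer. Let $\bO$ be the $J_m\bH$-orbit of $\nabla x$. If $m$ is large enough, then:
\begin{enumerate}
\item The stabilizer of $\nabla x$ projects into $\bS^\natural$ on points with values in a field.
\item Let $V\supset L$ be a valuation ring with fraction field $\Omega$, and let $j\in J_m\bH(\Omega)$. If $(\nabla x)j\in\bO(V)$, then $\bS^\natural\bar j\in(\bS^\natural\backslash\bH)(V)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The stabilizer is $J_m\bS$, and it is enough to consider $\bar L$-points. The transition maps between the groups $J_m\bS(\bar L)$ have Zariski closed images, so this inverse system satisfies the Mittag-Leffler condition. Hence, for large $m$, every element in the image of $J_m\bS(\bar L)\to\bS(\bar L)$ lifts to $\bS(\bar L[[h]])$, where $L$ is embedded through $\nabla$. For this embedding $\bar L((h))$ is separable over $L$, since $t+h$ is not a $p$-th power. So the lift lies in $\bS^\natural$, and so does its reduction modulo $h$.

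(2) The orbit map $J_m\bH\to\bO$ is faithfully flat of finite type. So $(\nabla x)j=(\nabla x)j'$ for a point $j'$ over a valuation ring $V'$ that dominates $V$. By (1), $\bS^\natural\bar j=\bS^\natural\bar j'$. This point is defined both over $\Omega$ and over $V'$, hence over $V$.
\end{proof}

\subsection{Notation and choices of the data}\label{ssec:data}
We treat Theorems \ref{thm:A} and \ref{thm:B} together. In the \emph{linear case} $\bW$ is a small representation and $x\in\bW(F)$. In the \emph{group case} $x\in G$; we then embed $\bG$ in a special linear group, and let $\bW$ be the space of matrices with the conjugation action.

\begin{notation}\label{not:data}$ $
\begin{enumerate}
\item Let $\bS$ be the stabilizer of $x$, and let $\bZ$ be the identity component of $\bS^\natural$. Thus $\bZ(F)$ is open and of finite index in $G_x$.
\item Let $\bX:=\bZ\backslash\bG$, with base point $x_0$, and let $d:=\dim\bX$. Let $\pi:\bX\to\bW$ be the map $x_0g\mapsto xg$.
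\item Choose $L$ that splits $\bG$ and a maximal torus of $\bZ$, and for which Proposition \ref{prop:GS} holds for $\bZ$. Identify $\bG_L$ with the base change of a split group over $\F_p$, and fix a Borel subgroup $\bB=\bT\bU$ of the latter. Let $2\rho$ be the sum of the positive roots.
\item Choose $m$ and $\bO\subset J_m\bW$ as in Lemma \ref{lem:jets}, for $\bH=\bG_L$. Choose a tuple $\varphi=(\varphi_i)$ of polynomials on $J_m\bW$ with $\bO=\bar\bO\smallsetminus\{\varphi=0\}$.
\item Spread out all these objects over an $m$-ring $R\subset L$, keeping the same letters. We take $R$ so large that:
\begin{itemize}
\item $\bW$ has an $R$-basis defined over $F$, and also an $R$-basis of weight vectors;
\item $\bX$ is smooth over $R$ and finite over $\bS^\natural\backslash\bG$, and $T_{x_0}\bX$ is free;
\item $J_m\bG\to\bO$ is faithfully flat;
\item Lemma \ref{lem:jets}(1) holds in every fiber over $\Spec R$.
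\end{itemize}
\end{enumerate}
\end{notation}

\begin{lemma}\label{lem:phi}
There is $C>0$ with the following property. Let $\sigma:R\to K_0$ be a specialization and let $K\supset K_0$ be a $t$-field. Then:
\begin{enumerate}
\item The map $\pi:\bX(K)\to\bW(K)$ has finite fibers, and $\varphi(\nabla\pi(\xi))\neq0$ for all $\xi\in\bX(K)$.
\item Let $v$ be a real valuation on $K$ whose ring $O$ contains $\sigma(R)$. Then for all $\xi\in\bX(K)$ and $\gamma\in\bG(O)$,
$$\hgt(\xi\gamma)\leq C\Bigl(\pol(\nabla\pi(\xi))+\max\bigl(0,v(\varphi(\nabla\pi(\xi)))\bigr)\Bigr).$$
\end{enumerate}
\end{lemma}
\begin{proof}
We may replace $K$ by its separable closure and write $\xi=x_0g$. Since $\sigma$ is a specialization, $\nabla\pi(\xi)=\sigma(\nabla x)\cdot\nabla g\in\bO(K)$. By Lemma \ref{lem:jets}(1) this point determines $\bS^\natural g$. This proves (1).

If (2) fails, take counterexamples for $C=1,2,\dots$ and form their limit as in \S\ref{ssec:limits}, with the left-hand sides as the scale. In the limit $\nabla\pi(\xi)$ has coordinates in $V$, and some $\varphi_i(\nabla\pi(\xi))$ is a unit. So $\nabla\pi(\xi)\in\bO(V)$. The proof of Lemma \ref{lem:jets}(2) applies over $R$, and $\bX$ is finite over $\bS^\natural\backslash\bG$, so $\xi\gamma\in\bX(V)$. The same reasoning applies if the $n$-th term of the scale is divided by $n$. For that scale the conclusion contradicts \eqref{eq:bounded}.
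\end{proof}

\section{The global inequality}\label{sec:global}
In this section we show that a piece of $\bX$ that has large height and bounded image in $\bW$, and that exists over almost every place, must have small volume.

\begin{definition}\label{def:model}
Fix a specialization $\sigma:R\to K_0$ and an integer $M\geq1$ prime to $p$.
\begin{enumerate}
\item An \emph{$M$-place} is a discretely valued field $K\supset K_0$ with completion $k((s))$, where $s^M=t-t_0$ and $t_0\in k$, whose valuation ring $O$ contains $\sigma(R)$. Its valuation is normalized by $\ord s=1$. The words ``almost every $M$-place'' mean that finitely many values of $t_0$ are excluded.
\item A \emph{model} over an $M$-place is a pair $(\cU,g)$. Here $\cU$ is a smooth separated $O$-scheme of finite type whose generic fiber is an open subscheme of $\bX_K$, and $g\in\bG(K)$ satisfies $x_0g\in\cU(O)$.
\item Translation by $g$ carries the lattice $\bigwedge^dT_{x_0}\bX_O$ to a lattice $\Lambda_g$ in $\bigwedge^dT_{x_0g}\bX_K$. The \emph{discrepancy} of the model is the integer $a$ such that $\bigwedge^dT_{x_0g}\cU=\varpi^a\Lambda_g$, where $\varpi\in O$ is a uniformizer.
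\item For a real $N\geq0$, the model is \emph{$N$-deep} if $\pol\pi(\xi)\leq M$ and $\hgt\xi\geq N$ for all $\xi\in\cU(O)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:global}
There are $\delta,C>0$, depending only on the data of Notation \ref{not:data}, with the following property. For any $\sigma,M,N,A$, if almost every $M$-place has an $N$-deep model of discrepancy at most $A$, then
$$A\geq\delta N-CM.$$
\end{theorem}

The proof occupies \S\S\ref{ssec:curves}--\ref{ssec:lower}. We fix $\sigma,M,N,A$ as in the theorem.

\subsection{The curves}\label{ssec:curves}
Take distinct $t_1,\dots,t_j\in k$, avoiding the excluded values, the branch points of $K_0/k(t)$, and the images of the poles of $\sigma(R)$. Put
$$K:=K_0\Bigl(\bigl(\textstyle\prod_i(t-t_i)\bigr)^{1/M}\Bigr).$$
Let $\cC$ be the smooth projective $k$-curve with function field $K$, and let $\gen$ be its genus. Let $Y\subset\cC$ be the set of points above the $t_i$. Each $y\in Y$ makes $K$ into an $M$-place. Let $\Sigma\subset\cC$ be the set of poles of $\sigma(R)$. Put
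$$\cC^\circ:=\cC\smallsetminus(Y\cup\Sigma),\qquad n:=|Y|,\qquad b:=Mn.$$
Fix a point $\infty\in\cC^\circ$. For $f\in K$ let $H(f)$ be the degree of its polar divisor.

\emph{In \S\S\ref{ssec:curves}--\ref{ssec:lower} the implied constants depend only on the data of Notation \ref{not:data}, and $n$ is large in terms of $\sigma$ and $M$.} Thus any quantity that is bounded independently of $n$ is $O(b)$. Examples are $|\Sigma|$, and $H(\sigma(r))$ for a fixed $r\in R$.

The different of $K/k(t)$ has degree $(M-1)n$ plus a bounded quantity. Hence $\gen=O(b)$. We claim that, for $i<m$,
\begin{equation}\label{eq:H}
H(\partial^{(i)}f)=O(H(f)+b).
\end{equation}
Indeed, let $s$ be a local parameter at a point with different exponent $e$. Solving $t(\nabla s)=t+h$ gives $\pol\partial^{(i)}s\leq2ie$; at a pole of $t$ one uses $1/t$ instead of $t$. Hence $\pol\partial^{(i)}f\leq(1+i)\pol f+2ie$, and \eqref{eq:H} follows by summation.

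At $y\in Y$ we have $\nabla s=s(1+h/s^M)^{1/M}$, so
\begin{equation}\label{eq:binom}
\partial^{(i)}s^a=\binom{a/M}{i}s^{a-iM}.
\end{equation}

\begin{lemma}\label{lem:local}
Let $y\in Y$, and let $C\geq0$ be an integer. Let $\Phi\neq0$ be a polynomial over $k((s))$ in variables $u_{\chi,i}$, where $\chi$ runs over a finite set and $i<m$. For every $\nu\geq1$, the tuples $u_\chi\in s^{-CM}k[[s]]$ that satisfy
$$\ord\Phi\bigl((\partial^{(i)}u_\chi)_{\chi,i}\bigr)\geq\ord\Phi+m\nu+m$$
lie, modulo $s^{m\nu-CM}$, in a closed set of codimension at least $\nu/\deg\Phi$.
\end{lemma}
\begin{proof}
Write $u_\chi=\sum_{a<m}s^{a-CM}u'_{\chi,a}$ with $u'_{\chi,a}\in k[[s^m]]$. By \eqref{eq:binom}, the vector $(\partial^{(i)}u_\chi)_i$ is obtained from $(u'_{\chi,a})_a$ by the matrix
$$\operatorname{diag}(s^{-iM})\cdot\left(\binom{a/M-C}{i}\right)_{i,a}\cdot\operatorname{diag}(s^{a-CM}).$$
The middle factor lies in $\mathrm{GL}_m(\F_p)$, because $a/M-C$ runs over all the residues modulo $m$. So the entries of the inverse matrix have order greater than $-m$. Thus $\Phi$ becomes a polynomial $\Phi'$ in $u'$ with $\ord\Phi'\leq\ord\Phi+m$.

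Decompose $\Phi'$ along the basis $1,s,\dots,s^{m-1}$ of $k((s))$ over $k((s^m))$, take the term of least order, and normalize it. We get a polynomial $\Psi$ over $k[[s^m]]$, non-zero modulo $s^m$, such that our tuples satisfy $\Psi(u')\equiv0\pmod{s^{m\nu}}$.

If $\Psi$ is constant modulo $s^m$, there are no such tuples. Otherwise, after a $k$-linear change of variables, the reduction of $\Psi$ is a scalar multiple of a polynomial that is monic in the first variable. Fix the other variables and factor $\Psi$ over an algebraic closure. The first variable must then agree with one of at most $\deg\Phi$ roots, up to order $m\nu/\deg\Phi$. This imposes at least $\nu/\deg\Phi$ conditions.
\end{proof}

\subsection{An upper bound on the dimension}\label{ssec:upper}
Fix a number $c$ that is independent of $n$. Let $\cE$ be a $\bG$-bundle on $\cC$. Call a rational section $\xi$ of the associated $\bX$-bundle \emph{deep} if at every $y\in\cC$ there is a trivialization of $\cE$ in which:
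\begin{itemize}
\item $\pol\pi(\xi)=0$, if $y\in\cC^\circ$;
\item $\pol\pi(\xi)\leq c$, if $y\in\Sigma$;
\item $\pol\pi(\xi)\leq M$ and $\hgt\xi\geq N$, if $y\in Y$.
\end{itemize}
The \emph{degree} of a $\bB$-bundle is the cocharacter $\mu$ of $\bT$ such that the line bundle attached to each character $\chi$ has degree $\pr\chi\mu$.

\begin{prop}\label{prop:upper}
There is $\delta>0$, depending only on the data, with the following property. Suppose that $\cE$ has a $\bB$-reduction of degree $\mu$, with $\pr\alpha\mu\geq-2\gen$ for every simple root $\alpha$. Then the vectors $\pi(\xi)$, for deep $\xi$, lie in a constructible subset of a finite-dimensional $k$-space, of dimension at most
$$\pr{2\rho}\mu-\delta Nn+O(b).$$
\end{prop}
\begin{proof}
We will choose a large constant $\Lambda$, and then $\delta$ small in terms of $\Lambda$. The implied constants do not depend on $\Lambda$ or $\delta$, except at the end of Step 3.

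\step1{In a suitable generic trivialization, every coordinate $w_\chi$ of weight $\chi$ of the vector $w:=\pi(\xi)$ satisfies
\begin{equation}\label{eq:box}
w_\chi\in H^0(D+\pr\chi\mu\infty).
\end{equation}
Here $D\geq0$ is independent of $\xi$, has degree $O(b)$, and has multiplicity $M$ along $Y$.}
Let $\mathcal A$ be the adeles of $K$, let $\hat O$ be the integral adeles, and let $\varpi$ be a uniformizer placed at $\infty$. Represent $\cE$ by $e\in\bG(\mathcal A)$, so that $\xi\in\bX(K)$ reads $\xi e_y$ in a trivialization at $y$. We may take $e=ua$ with $u\in\bU(\mathcal A)$ and $a\in\bT(\mathcal A)$.

Every line bundle of degree $0$ has the form $\mathcal O(D'-2\gen\infty)$, with $D'\geq0$ disjoint from $Y$. So we may assume that $a=\varpi^{-\mu}a_0$, where $a_0$ is trivial on $Y$ and has total pole order $O(b)$.

Choose a cocharacter $\lambda$ of size $O(b)$ with $\pr\alpha{\mu+\lambda}>2\gen-2$ for all positive roots $\alpha$. Put $a':=a\varpi^{-\lambda}$. The line bundles attached to $a'$ and the positive roots have no $H^1$. Filtering $\bU$ by root groups gives $\bU(\mathcal A)=\bU(K)\,a'\bU(\hat O)a'^{-1}$. Hence we may assume that $e=\varpi^{-\mu}a_0\,\varpi^{-\lambda}u_\infty\varpi^{\lambda}$, where $u_\infty$ is integral and placed at $\infty$. This gives \eqref{eq:box}.

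\step2{Choice of a scale and of coordinates.}
Let $\Pi$ be the multiset of weights of $\bW$ in the linear case, and the set of roots in the group case. Put $T_0:=\max(b,\delta Nn)$. There is $T=\Lambda^jT_0$, with $0\leq j\leq|\Pi|$, such that no $|\pr\chi\mu|$ with $\chi\in\Pi$ lies in $(T,\Lambda T]$. Let $\Pi^+:=\{\chi\in\Pi\mid\pr\chi\mu>\Lambda T\}$.

We claim that $w=Q(w_0,u)$, where:
\begin{itemize}
\item $Q$ is a polynomial map over $R$, taken from a fixed finite list and independent of $\xi$;
\item $w_0$ is a tuple of elements of $H^0(CD+\lceil CT\rceil\infty)$;
\item $u=(u_\chi)_{\chi\in\Pi^+}$ and $u_\chi\in H^0(CD+\pr\chi\mu\infty)$.
\end{itemize}
Here $C$ is a constant positive integer. In the linear case this is clear, since for large $\Lambda$ the coordinates with $\pr\chi\mu<-\Lambda T$ vanish by \eqref{eq:box}.

Consider the group case. Enlarge $D$ on $\Sigma$ so that the finitely many elements of $\sigma(R)$ used below lie in $H^0(D)$. A regular function $f$ on $\bG$ of weight $\chi$ under conjugation is a polynomial of weight $\chi$ in the matrix entries. So, for finitely many given $f$,
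\begin{equation}\label{eq:box.f}
f(w)\in H^0(CD+\pr\chi\mu\infty).
\end{equation}
Let $\bP$ be the standard parabolic subgroup whose Levi factor has the simple roots with $\pr\alpha\mu\leq T$. The roots of this Levi factor satisfy $\pr\alpha\mu=O(T)$. Hence, for large $\Lambda$, the roots of the unipotent radical of $\bP$ are exactly the elements of $\Pi^+$.

Let $\beta\in\Pi^+$ be simple. Take an irreducible representation whose highest weight is a positive multiple of the fundamental weight of $\beta$. The matrix coefficients from the highest weight vector to the other weight spaces have weights $\chi=-\sum n_\alpha\alpha$, with all $n_\alpha\geq0$ and $n_\beta\geq1$. For these $\pr\chi\mu\leq-\Lambda T+O(T)$, so they vanish at $w$ by \eqref{eq:box.f}. Thus $w$ preserves the highest weight line. As $\beta$ was arbitrary, $w\in\bP(K)$.

Let $w_0$ be the matrix of the Levi component of $w$, and let $u$ consist of the root coordinates of its unipotent component. These functions on $\bP$ extend to functions of the same weights on $\bG$. So \eqref{eq:box.f} gives the claim.

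\step3{The trivial bound.}
The tuple $w_0$ lies in a space of dimension $O(T)$. The tuple $u$ lies in a space of dimension at most
$$\sum_{\chi\in\Pi^+}\pr\chi\mu+O(b)\leq\sum_\alpha\max(0,\pr\alpha\mu)+O(b)=\pr{2\rho}\mu+O(b).$$
In the linear case this is where smallness is used. If $\delta Nn\leq b$, then $T\leq\Lambda^{|\Pi|}b$ and the proposition follows. From now on assume that $\delta Nn>b$, that is, $M<\delta N$.

\step4{The gain from the heights.}
At $y\in Y$ we have $\pol\nabla w=O(M)$, by \eqref{eq:binom}. So for small $\delta$, Lemma \ref{lem:phi} gives a constant $c_1>0$ such that
\begin{equation}\label{eq:phi.small}
\varphi(\nabla w)\neq0,\qquad\ord_y\varphi(\nabla w)\geq c_1N\quad(y\in Y).
\end{equation}
These conditions define a locally closed set $\cP$ of pairs $(w_0,u)$. Fix $w_0$ over which $\cP$ is non-empty. For some $i$ we have $\varphi_i(\nabla Q(w_0,u))=\Phi((\partial^{(j)}u_\chi)_{\chi,j})$ with a non-zero polynomial $\Phi$ over $K$. Its degree is $O(1)$, and by \eqref{eq:H} its coefficients have $H=O(T)$. A non-zero coefficient therefore has $O(T)$ zeros. Hence $\ord_y\Phi\leq O(T/n)$ at no fewer than $n/2$ points $y\in Y$.

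Put $\nu:=\lfloor\Lambda T/(2mn)\rfloor$. Since $T\geq n$, for large $\Lambda$ we have $\nu\geq\Lambda T/(4mn)$. Since $T/n\leq\Lambda^{|\Pi|}\delta N$, for small $\delta$ we have $c_1N\geq\ord_y\Phi+m\nu+m$ at the points just chosen. So Lemma \ref{lem:local} applies at each of them.

For large $\Lambda$ and $\chi\in\Pi^+$ we also have $\pr\chi\mu-m\nu n\geq\Lambda T/2>2\gen-2$. By Riemann--Roch, the space of $u$ maps onto the product, over $y\in Y$, of the spaces of jets that appear in Lemma \ref{lem:local}. Thus the fiber of $\cP$ over $w_0$ has codimension at least $n\nu/(2\deg\Phi)\geq c_2\Lambda T$, for a constant $c_2>0$. Consequently, for large $\Lambda$,
$$\dim\cP\leq\pr{2\rho}\mu+O(T)-c_2\Lambda T\leq\pr{2\rho}\mu-T\leq\pr{2\rho}\mu-\delta Nn.\qedhere$$
\end{proof}

\subsection{A lower bound on the dimension}\label{ssec:lower}
We use the following known facts.
\begin{enumerate}[(i)]
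\item A $\bG$-bundle on a family of smooth projective curves becomes Zariski locally trivial after a surjective \'etale base change \cite[Theorem 2]{DS95}.
\item Over an algebraically closed field, every $\bG$-bundle on $\cC$ has a $\bB$-reduction whose degree $\mu$ satisfies $\pr\alpha\mu\geq-2\gen$ for all simple $\alpha$ \cite[Satz 2.2.6]{Har68}.
\item The stacks $\Bun_\bG$ and $\Bun^\mu_\bB$ are smooth. By Riemann--Roch their dimensions are $(\gen-1)\dim\bG$ and $(\gen-1)\dim\bB-\pr{2\rho}\mu$.
\item Let $\cB$ be an irreducible variety, and let $\cX\to\cC\times\cB$ be smooth, separated and of finite type. The pairs $(\beta,\xi)$, where $\xi$ is a section over $\cC\times\{\beta\}$, form an algebraic space locally of finite type. Its dimension at $(\beta,\xi)$ is at least $\dim\cB+\chi(\cC,\xi^*T_{\cX/\cC\times\cB})$. This is Mori's estimate from obstruction theory, cf. \cite[\S II.1]{Kol96}.
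\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:global}]$ $
\step1{One bundle with one section.}
For $y\in Y$ take an $N$-deep model $(\cU_y,g_y)$ of discrepancy at most $A$. At each place of $K_0$ below $\Sigma$ choose a smooth affine model of a Zariski neighborhood of $x_0$, to which $x_0$ extends. One gets such a model by placing $x_0$ at the origin of an affine space and rescaling the coordinates. For $y\in\Sigma$ let $\cU_y$ be its base change, and let $g_y:=1$. On these $\cU_y$ we have $\pol\pi\leq c$, with $c$ independent of $n$.

Let $\cE_0$ be the bundle that is trivial on $\cC^\circ$ and is glued by $g_y$ at each $y\in Y\cup\Sigma$. The constant section $x_0$ over $\cC^\circ$ reads $x_0g_y$ at $y$, so it extends to $\cU_y$.

\step2{A family.}
Take a smooth morphism $\cB\to\Bun_\bG$ from an irreducible variety, with a point $\beta_0$ over $\cE_0$. By (i), after passing to an \'etale neighborhood of $\beta_0$, the universal bundle is trivial near $\{y\}\times\cB$ for every $y\in Y\cup\Sigma$. We may assume that these trivializations extend those of $\cE_0$.

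Over $\cC^\circ\times\cB$ take the associated $\bX$-bundle. Spread out each $\cU_y$ to a neighborhood of $y$, pull it back to a neighborhood of $\{y\}\times\cB$, and glue it in along the open immersion given by the trivialization. We obtain a smooth separated morphism $\cX\to\cC\times\cB$ of finite type, with a section $\xi_0$ over $\beta_0$. Every section of $\cX$ over a point of $\cB(k)$ is deep.

A generator of $\bigwedge^dT_{x_0}\bX$ trivializes $\det\xi_0^*T_{\cX/\cC\times\cB}$ on $\cC^\circ$. Its order at $y\in Y$ is minus the discrepancy, and its orders on $\Sigma$ are bounded independently of $n$. Thus
$$\chi_0:=\chi(\cC,\xi_0^*T_{\cX/\cC\times\cB})\geq-An-O(b).$$

\step3{Comparison of the dimensions.}
By (iv) there is an irreducible variety $\cM$, quasi-finite over the space of sections, with $\dim\cM\geq\dim\cB+\chi_0$. Let $\cB'$ be the closure of its image in $\cB$. Apply (ii) at a geometric generic point of $\cB'$, and let $\mu$ be the resulting degree. Then a dense open subset of $\cB'$ lies in the image of $\cB\times_{\Bun_\bG}\Bun_\bB^\mu$. By (iii),
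$$\dim\cB'\leq\dim\cB-(\gen-1)\dim\bU-\pr{2\rho}\mu.$$
Hence for a general $\beta\in\cB'(k)$ the fiber $\cM_\beta$ is non-empty, and
$$\dim\cM_\beta\geq\pr{2\rho}\mu-An-O(b).$$
The morphism $\xi\mapsto\pi(\xi)$ on $\cM_\beta$ has finite fibers on $k$-points, by Lemma \ref{lem:phi}(1). So Proposition \ref{prop:upper} gives
$$\dim\cM_\beta\leq\pr{2\rho}\mu-\delta Nn+O(b).$$
Compare the two bounds and divide by $n$.
\end{proof}

\subsection{Unimodularity}
\begin{cor}\label{cor:unimod}
The $F$-variety $\bX$ has a non-zero $\bG$-invariant $d$-form $\omega$. The group $G_x$ is unimodular.
\end{cor}
\begin{proof}
Let $\chi$ be the character by which $\bZ$ acts on $\bigwedge^dT_{x_0}\bX$, and suppose that $\chi\neq1$. Since $\bZ$ is smooth and connected, its maximal torus has a cocharacter $\lambda$ with $\pr\chi\lambda\neq0$. Take any specialization, and $M=1$. For an integer $j$, the pair $(\bX_O,\lambda(\varpi)^j)$ is a $0$-deep model of discrepancy $\pm j\pr\chi\lambda$. For a suitable $j$ this contradicts Theorem \ref{thm:global}.

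So $\omega$ exists, and $|\omega|$ is an invariant measure on the open subset $x_0G\cong\bZ(F)\backslash G$ of $\bX(F)$. Since $G$ is unimodular, so is $\bZ(F)$, and hence so is $G_x$.
\end{proof}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proof}
It remains to turn the polydiscs of Proposition \ref{prop:disc} into models. In Lemma \ref{lem:arc} the element $t$ is a constant, while in an $M$-place it is $t_0+s^M$. The inequality \eqref{eq:der.bounded} lets us make this perturbation with $M$ much smaller than $N$.

\subsection{Passage to almost every place}
\begin{lemma}\label{lem:transfer}
Let
\begin{itemize}
\item $a$ be a finite tuple in $V_L$,
\item $P_i$ be finitely many polynomials over $L$,
\item $I_i$ be a neighborhood of $v_i:=v(P_i(a))$ in $\R\cup\{\infty\}$,
\item $\epsilon>0$.
\end{itemize}
Then there are
\begin{itemize}
\item an $m'$-ring $R'$, with $m'\geq m$, that contains $R$, the coefficients of the $P_i$, and any prescribed finite subset of $L$,
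\item a specialization $\sigma$ of $R'$,
\item positive integers $N,M$ with $p\nmid M$ and $\epsilon N\leq M\leq2\epsilon N$,
\end{itemize}
such that almost every $M$-place contains a tuple $a'$ with $\ord P_i^\sigma(a')/N\in I_i$ for all $i$.
\end{lemma}
\begin{proof}
Choose $C_0>0$ with $v(a)>-C_0$, and put $C_1:=C_0\max_i\deg P_i$. Shrinking the $I_i$, we may assume that for some $C_2$ we have $I_i=(C_2,\infty]$ if $v_i=\infty$, and $I_i\subset(-\infty,\min(C_2,v_i+\epsilon/2))$ otherwise. Choose a power $m'\geq m$ of $p$ with $\epsilon m'>C_1+C_2$, and an $m'$-ring $R'$ that contains the required elements.

Let $\tilde a(h)$ be the truncation of $\nabla a$ below degree $m'$. Let $\tilde P_i(h,\cdot)$ be obtained from $P_i$ by applying the same truncated expansion to its coefficients. Then $\tilde P_i(h,\tilde a(h))\equiv\nabla(P_i(a))\pmod{h^{m'}}$. By \eqref{eq:der.bounded} and Lemma \ref{lem:arc} we can replace the coefficients of $\tilde a$ by elements of $\bar L((s))$ of order greater than $-C_0N$, with $N$ large, so that the following holds. The coefficient of $h^j$ in $\tilde P_i(h,\tilde a(h))$ has $\ord/N$
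\begin{itemize}
\item in $I_i$, for $j=0$;
\item greater than $\min(C_2,v_i-\epsilon/2)$, for $0<j<m'$.
\end{itemize}
For $j\geq m'$ its order is at least $-C_1N$.

Choose $M$ as in the statement and put $a'':=\tilde a(s^M)$. These estimates give $\ord\tilde P_i(s^M,a'')/N\in I_i$. This remains true if we truncate $a''$ to Laurent polynomials of a large degree.

Let $R''\subset\bar L$ be generated over $R'$ by the coefficients of $a''$, and by the inverses of the lowest coefficients of those $\tilde P_i(s^M,a'')$ for which $v_i<\infty$. By Chevalley's theorem, after inverting an element of $R'$ we may assume that every homomorphism $R'\to k$ extends to $R''$.

Take any specialization $\sigma$ of $R'$. For almost every $M$-place we have $\sigma(R')\subset k[[t-t_0]]$. Let $\bar\sigma:R'\to k$ be the reduction of $\sigma$, and extend it to $R''$. Taylor's formula gives
$$\sigma(r)\equiv\sum_{j<m'}\bar\sigma(\partial^{(j)}r)s^{Mj}\pmod{s^{Mm'}}\qquad(r\in R').$$
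Put $a':=\bar\sigma(a'')$. Then $P_i^\sigma(a')$ differs from $\bar\sigma(\tilde P_i(s^M,a''))$ by terms of order at least $Mm'-C_1N>C_2N$. So $a'$ satisfies the required conditions. They are open, so we can move $a'$ from the completion to the field itself.
\end{proof}

\subsection{Exponential decay of the mass}
Let $\omega$ be as in Corollary \ref{cor:unimod}, and let $\delta,C$ be as in Theorem \ref{thm:global}. We may assume that $d\geq1$.

\begin{theorem}\label{thm:decay}
Let $\mathcal K\subset\bW(F)$ be compact. Then for all large $T$,
$$|\omega|\bigl(\{\xi\in x_0G\mid\pi(\xi)\in\mathcal K,\ \hgt\xi=T\}\bigr)\leq\ell^{-\delta T/2}.$$
\end{theorem}
\begin{proof}
Suppose that this fails for a sequence $T_n\to\infty$. Fix a small $\epsilon>0$.

\step1{The limit point.}
Apply Proposition \ref{prop:disc} with $\kappa=\delta/2$, and with $F_0$ over which $\pi$ is also defined. We get $\xi$, $z_1,\dots,z_d$, $r_1,\dots,r_d$ and $\tau$. With respect to $v$ we have $\pol\pi(\xi)=0$ and $\hgt\xi=1$.

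The fiber of $\bG\to\bX$ over $\xi$ is a $\bZ$-torsor over $V_L$. It has a point over the fraction field, because $\xi_n\in x_0G$. By Proposition \ref{prop:GS}, $\xi=x_0g$ with $g\in\bG(V_L)$.

\step2{Equations for the polydisc.}
Choose a primitive element $z_0$ of $E/F_0(z_1,\dots,z_d)$. Let $f\in F_0[Z_0,\dots,Z_d]$ be the irreducible relation between the $z_i$, and put $f':=\partial f/\partial Z_0$. Choose a multiple $\Delta$ of $f'$ such that $(z_0,\dots,z_d)$ identifies a non-empty open set $\bX'\subset\bX$ with $\{f=0,\ \Delta\neq0\}$, and such that one homogeneous coordinate does not vanish on $\bX'$.

Consider the coordinates of $\pi$, the dehomogenized projective coordinates, and the dehomogenized $\beta_i$. On $\bX'$, write each non-zero one as a polynomial divided by a power of $\Delta$. Let $\cP$ consist of these numerators, $\Delta$ and $f'$. The functions $\pol\pi$ and $\hgt$ on $\bX'$ are determined by the valuations of the elements of $\cP$.

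Let $\psi$ be a truncation of $\tau z_0$, let $r_0\in V_F^\times$, and put
$$\Psi(u_0,\dots,u_d):=\bigl(\psi(u_1,\dots,u_d)+r_0u_0,\ z_1+r_1u_1,\ \dots,\ z_d+r_du_d\bigr).$$
For a polynomial $P$ over $F_0$, with divided derivatives $P^{(i)}$ in $Z_0$, we have
$$P\circ\Psi=\sum_i\tau\bigl(P^{(i)}(z_0,\dots,z_d)\bigr)\,(r_0u_0+\psi-\tau z_0)^i.$$
Also $\tau e\approx e$ for every $e\in E^\times$. Choose $v(r_0)$ large, and then $\psi$ with $v(\psi-\tau z_0)>v(r_0)$. We obtain
\begin{equation}\label{eq:chart}
P\circ\Psi\approx P(\Psi(0))\quad(P\in\cP),\qquad f\circ\Psi\approx r_0f'(\Psi(0))\,u_0.
\end{equation}

\step3{Specialization.}
The group $\bG_L$ is covered by translates of the big cell, and $V_L$ is local. So $g$ is a $V_L$-point of an open subset of $\bG_L$ that maps into $\bX'$ and is isomorphic to a principal open subset of an affine space.

Take as parameters the coordinates of $g$ in that affine space, the $r_i$, and the non-constant coefficients of $\psi$. They determine $\Psi$, since $\Psi(0)=x_0g$. Every quantity considered above is a polynomial in the parameters, divided by a power of one polynomial of finite valuation. Apply Lemma \ref{lem:transfer} to all these polynomials. We take $R'$ so large that the above open immersions and identities hold over it, and that $\omega$ generates $\bigwedge^dT^*_{x_0}\bX_{R'}$.

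We get $\sigma,N,M$ with $\epsilon N\leq M\leq2\epsilon N$. Over almost every $M$-place $K$ we get $g\in\bG(K)$ and a map $\Psi$ of the same shape. For these, $\Psi(0)=x_0g$, all the $r_i$ are non-zero, \eqref{eq:chart} holds, and
\begin{gather*}
\pol\pi(x_0g)\leq\epsilon N,\qquad\hgt(x_0g)\geq(1-\epsilon)N,\\
\ord\bigl((\omega/dz)(x_0g)\,r_1\cdots r_d\bigr)\leq(\delta/2+2\epsilon)N.
\end{gather*}

\step4{The model.}
Put $\tilde f:=(f\circ\Psi)/(r_0f'(\Psi(0)))$ and $\tilde\Delta:=(\Delta\circ\Psi)/\Delta(\Psi(0))$. By \eqref{eq:chart} they have coefficients in $O$, and they reduce to $u_0$ and to $1$. Let
$$\cU:=\Spec O[u_0,\dots,u_d,\tilde\Delta^{-1}]/(\tilde f).$$
The map $\Psi$ is an automorphism of $\A^{d+1}_K$, so it identifies the generic fiber of $\cU$ with $\bX'_K$. The origin goes to $x_0g$. The derivative $\partial\tilde f/\partial u_0$ is invertible on both fibers, so $(u_1,\dots,u_d):\cU\to\A^d_O$ is \'etale. Thus $(\cU,g)$ is a model.

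By \eqref{eq:chart} each $P\in\cP$ has constant order on $\cU(O)$. So the model is $(1-\epsilon)N$-deep. Since $\omega=(\omega/dz)\,r_1\cdots r_d\,du_1\wedge\dots\wedge du_d$, its discrepancy is at most $(\delta/2+2\epsilon)N$.

\step5{Completion of the proof.}
Apply Theorem \ref{thm:global} to $\sigma|_R$ and divide by $N$. We get
$$\delta/2+2\epsilon\geq\delta(1-\epsilon)-2C\epsilon.$$
The constants $\delta$ and $C$ do not depend on $\epsilon$, so this is false for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Unimodularity is Corollary \ref{cor:unimod}. Sets of bounded height are relatively compact in $\bX(F)$, so they have finite measure. Summing Theorem \ref{thm:decay} over $T$ shows that $\{g\in\bZ(F)\backslash G\mid xg\in\mathcal K\}$ has finite measure for every compact $\mathcal K$. Since $\bZ(F)$ has finite index in $G_x$, the integrals converge absolutely.
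\end{proof}

\appendix
\section{Generically trivial torsors}\label{sec:GS}
Here we prove a statement of Grothendieck--Serre type. For reductive groups over arbitrary valuation rings it is due to Guo \cite{Guo}. For smooth groups over smooth varieties it is due to Bouthier, \v Cesnavi\v cius and Scavia \cite{BCS25}. We need smooth groups over the ring $V_L$ of Notation \ref{not:VL}. The guiding principle, that certain non-proper homogeneous spaces behave like proper ones on separable points, is taken from \cite{GGM14,BCS25}.

\begin{prop}\label{prop:GS}
Let $\bZ$ be a smooth connected affine $F$-group. If $L$ is large enough, then for any scale, every $\bZ$-torsor over $V_L$ that has a point over the fraction field has a $V_L$-point.
\end{prop}
\begin{proof}
Write $V=V_L$. Let $V'$ be its strict henselization, and let $\Omega\subset\Omega'$ be the fraction fields. Then $V'$ is a valuation ring that contains $L^{sep}$, its residue field is separable over $L$, and $V'\cap\Omega=V$.

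Let $\cT$ be a left torsor over $V$ under a group scheme $\bH$, and let $\theta\in\cT(\Omega)$. Suppose that, for a subgroup scheme $\bH'\subset\bH$, the image of $\theta$ in $\bH'\backslash\cT$ is a $V$-point. Then the fiber over it is an $\bH'$-torsor inside $\cT$ that contains $\theta$, so we may \emph{reduce to $\bH'$}. We do this several times.

\step1{Reduction to a triangular group.}
Embed $\bZ$ in a general linear group, and let it act on the full flag variety. Among the orbits of $F^{sep}$-points choose one of minimal dimension. Its boundary has no $F^{sep}$-points, and hence no points over any separable extension of $F$.

Let $\bT_0$ be a maximal torus of $\bZ$. Taking a limit along a generic cocharacter, we find in this orbit an $F^{sep}$-point fixed by $\bT_0$. Choose $L$ over which this flag is defined and $\bT_0$ is split. Let $\bB_0$ be the Borel subgroup that stabilizes the flag, and let $\bU_0$ be its unipotent radical. Put $\bH:=\bZ\cap\bB_0$ and $\bN:=\bZ\cap\bU_0$, as schemes.

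The twist of the orbit closure by $\cT$ is proper over $V$, and contains $\bH\backslash\cT$ as an open subset. So the image of $\theta$ extends to a $V$-point of this twist. Over $V'$ the torsor is trivial, so the special point cannot lie in the boundary. We reduce to $\bH$.

\step2{Reduction to $\bN$.}
The group $\bH/\bN$ embeds in a torus and contains $\bT_0$. Since $\bT_0$ is geometrically a maximal torus of $\bH$, the quotient $(\bT_0\bN)\backslash\bH$ is finite. By properness we reduce to $\bT_0\ltimes\bN$. Now $\bN\backslash\cT$ is a $\bT_0$-torsor over a local ring, so it has a $V$-point. After translating $\theta$ by an element of $\bT_0(\Omega)$ we reduce to $\bN$.

\step3{Reduction to $\bN^\natural$.}
Torsors under $\bU_0$ over $V$ are trivial. So $\cT$ is the fiber of $\bU_0\to\bN\backslash\bU_0$ over a $V$-point, and $\theta\in\bU_0(\Omega)$. By Chevalley's theorem, and since $\bN$ has no non-trivial characters, $\bN$ is the stabilizer of a vector $y$ in a representation of $\bU_0$.

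The vector $y\theta$ has coordinates in $V$. By \eqref{eq:der.bounded} so does $\nabla(y\theta)=(\nabla y)\nabla\theta$. Orbits of the unipotent group $J_m\bU_0$ in an affine space are closed, so this is a $V$-point of the orbit of $\nabla y$. By Lemma \ref{lem:jets}(2), with $m$ large, we reduce to $\bN^\natural$.

\step4{Smooth unipotent groups.}
We use Tits' structure theory \cite[B.1.7, B.1.13, B.3.2--B.3.4]{CGP15}. The group $\bN^\natural$ has a split unipotent normal subgroup $\bN_s$ such that the identity component of $\bQ:=\bN^\natural/\bN_s$ is wound. Over $L^{sep}$, a wound group is an iterated extension of smooth groups of the form $\{P=0\}\subset\mathbb G_a^r$. Here $P$ is an additive polynomial whose principal part $\sum_ic_ia_i^{p^{e_i}}$ has no non-trivial zero over $L^{sep}$.

We claim that $\bQ(\Omega')=\bQ(V')$. This property holds for finite groups, and it passes to extensions of smooth groups because $V'$ is strictly henselian. So consider a non-integral $\Omega'$-point $(a_i)$ of $\{P=0\}$. Among the indices for which $a_i^{p^{e_i}}$ has the least valuation, let $j$ be one with the largest $e_j$. Divide the equation by $a_j^{p^{e_j}}$ and reduce it modulo the maximal ideal. Only the principal terms with these indices survive, and the residues of the elements $a_i/a_j^{p^{e_j-e_i}}$ give a non-trivial zero of the principal part. This is impossible, since the residue field is separable over $L^{sep}$.

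The scheme $\bN_s\backslash\cT$ becomes isomorphic to $\bQ$ over $V'$, so all its $\Omega$-points are $V$-points. We reduce to $\bN_s$, and all $\bN_s$-torsors over $V$ are trivial.
\end{proof}

\end{document}
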